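\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\title{Torsion-free homology and $\SU(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

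\begin{document}

\begin{abstract}
Suppose that the first homology of a closed, orientable, prime 3-manifold $Y$ is nonzero and torsion-free. We show that $\pi_1(Y)$ has a non-abelian $\SU(2)$ representation unless $Y$ is $S^1\times S^2$ or $T^3$. If $b_1(Y)$ is $1$ or $2$ and the Thurston norm is nonzero, then torsion of order up to $5$ can be allowed, but not torsion of order $6$. Both results follow from a lower bound on the number of Chern--Simons values of flat connections, which requires no nondegeneracy hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Which closed 3-manifold groups have a non-abelian representation in $\SU(2)$? For homology spheres this is Problem 3.105(A) on Kirby's list \cite{kirby}, and such representations have been found for surgeries on knots \cite{km-su2}, for toroidal manifolds \cite{lpcz,bs-splicing}, and for manifolds of Heegaard genus 2 \cite{bs-genus2}. One might expect the case $b_1>0$ to be easier, because irreducible manifolds then carry taut foliations. But the representations that Kronheimer and Mrowka obtain from these foliations \cite[Theorem~3]{km-p} take values in $\SO(3)$, and they are only guaranteed to be nontrivial when $w_2\neq 0$, which is exactly when they fail to lift to $\SU(2)$.

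Our main theorem settles the counterpart of Kirby's problem for positive first Betti number.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed, orientable, prime 3-manifold with $H_1(Y;\Z)\cong\Z^b$ for some $b\geq1$. Unless $Y$ is $S^1\times S^2$ or $T^3$, some representation $\pi_1(Y)\to\SU(2)$ has non-abelian image.
\end{theorem}

A manifold with no such representation is called \emph{$\SU(2)$-abelian}. The classification of these manifolds is open (see \cite[\S1]{blsy}), and Theorem~\ref{thm:main} reduces the case of torsion-free homology to Kirby's problem. The difficult ranks are $b=1$ and $b=3$. The theorem was known for $0$-surgeries on knots in $S^3$ \cite[Theorem~1]{km-su2}, which do not account for all irreducible manifolds with $b=1$ \cite{hkmp}, and for geometric manifolds that are not hyperbolic \cite{sz-menagerie}. To our knowledge it was not known whether a hyperbolic homology $S^1\times S^2$ or homology $T^3$ could be $\SU(2)$-abelian.

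Zentner \cite{zentner} proved that all homology spheres but $S^3$ have irreducible $\SL_2(\C)$ representations, so for that group we get a statement with no cases left over.

\begin{corollary}\label{cor:sl2}
A closed, orientable 3-manifold with torsion-free first homology has an irreducible representation $\pi_1(Y)\to\SL_2(\C)$ unless it is $S^3$, $S^1\times S^2$, or $T^3$.
\end{corollary}

The hypothesis on torsion in Theorem~\ref{thm:main} cannot be dropped. All of the following are irreducible and $\SU(2)$-abelian:
\begin{itemize}
\setlength{\itemsep}{0.4em}
\item The torus bundle with monodromy of order $4$, whose first homology is $\Z\oplus\Z/2\Z$, and the circle bundle over $T^2$ with Euler number $2$, whose first homology is $\Z^2\oplus\Z/2\Z$. These appear in \cite[Theorem~1.2]{sz-menagerie}.
\item A genus-2 surface bundle over $S^1$ with first homology $\Z^3\oplus\Z/2\Z$.
\item A genus-2 surface bundle over $S^1$ with first homology $\Z\oplus\Z/6\Z$.
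\end{itemize}
We construct the last two in Proposition~\ref{prop:examples}. We do not classify the examples with torsion, but we can show that the last one is as small as possible.

\begin{theorem}\label{thm:torsion}
Let $Y$ be a closed, orientable, irreducible 3-manifold with $b_1(Y)\in\{1,2\}$, and suppose that the torsion subgroup of $H_1(Y;\Z)$ has order at most $5$. If the Thurston norm of $Y$ is not identically zero, for instance if $Y$ is hyperbolic, then $Y$ is not $\SU(2)$-abelian.
\end{theorem}

Our strategy comes from Baldwin and Sivek's work on Heegaard genus 2. To handle homology of order 5, they place an $\SU(2)$-abelian manifold $Y$ inside a closed symplectic 4-manifold, following \cite{km-p}, and stretch the neck along $Y$. The lack of irreducible flat connections then forces the Donaldson invariants to vanish, contradicting \cite{sivek}. The same argument rules out taut foliations \cite[Proposition~4.3 and Corollary~4.5]{bs-genus2}. It requires $Y$ to be a rational homology sphere whose reducible flat connections are nondegenerate, and nondegeneracy is likewise assumed in recent work on surgeries \cite{li-ye,gme}. In our setting the reducibles come in families and can be degenerate: when $b=1$, this happens at each root of the Alexander polynomial on the unit circle. The surface bundles above show that such reducibles really can support nonzero Donaldson invariants.

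We therefore keep the neck-stretching argument, but count energy instead of dimensions. We evaluate the Donaldson invariant on many copies of a surface in $Y$, spaced far apart along the neck. Each copy, or small group of copies, forces an instanton to descend from one critical value of the Chern--Simons functional to a lower one. If there are too few critical values, then this uses more energy than the index formula provides. This way of forcing descents is the Lusternik--Schnirelmann argument familiar from symplectic Floer theory \cite{floer,schwarz}. Chern--Simons values have also long been used to bound the energy of instantons, as in \cite{furuta,daemi,taniguchi}. The outcome here is the following inequality.

\begin{theorem}\label{thm:cs}
Let $Y$ be a closed, oriented, irreducible 3-manifold with $b_1(Y)>0$. Suppose that its $\SU(2)$ character variety has dimension $d$, and that the Chern--Simons invariants of flat $\SU(2)$ connections on $Y$ take exactly $N$ values in $\R/\Z$. Then
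\[ \big(\lfloor d/2\rfloor+1\big)\cdot N\geq 2, \]
and the left side is at least $4$ if the Thurston norm of $Y$ is not identically zero.
\end{theorem}

The first bound is attained by $T^3$, and the second by both of our surface bundles. As an application, an irreducible homology $S^1\times S^2$ with nonzero Thurston norm has at least three conjugacy classes of irreducible representations. Indeed, if there are finitely many then $d=1$, so $N\geq4$, and the reducibles account for only one value.

Since nondegeneracy plays no role, we can also recognize some manifolds from the bare topology of the representation variety $\sR(Y)=\Hom(\pi_1(Y),\SU(2))$, in the spirit of the characterization of the trefoils in \cite[Theorem~1.3]{bs-genus2}.

\begin{theorem}\label{thm:recognition}
Let $Y$ be a closed, orientable 3-manifold. Then $\sR(Y)$ is homeomorphic to $\SU(2)^n$ if and only if $Y$ is the connected sum of $n$ copies of $S^1\times S^2$ and an $\SU(2)$-abelian homology sphere.
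\end{theorem}

\subsection*{Organization}

Section~\ref{sec:neck} contains the neck-stretching argument, and in Section~\ref{sec:symplectic} we apply it to symplectic 4-manifolds to prove Theorem~\ref{thm:cs}. We deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:sl2} in Section~\ref{sec:torsion-free}, and Theorem~\ref{thm:recognition} in Section~\ref{sec:recognition}. In Section~\ref{sec:torsion} we prove Theorem~\ref{thm:torsion} and construct the two surface bundles.

\section{From Donaldson invariants to Chern--Simons values}\label{sec:neck}

For a closed, connected manifold $M$, we write $\sR(M)=\Hom(\pi_1(M),\SU(2))$, and we let $\sX(M)$ be its quotient by conjugation. Both are compact semialgebraic sets, hence finite polyhedra.

Fix a closed, connected, oriented 3-manifold $Y$. The energy of a connection $A$ on a 4-manifold is $\frac{1}{8\pi^2}\int|F_A|^2$. We normalize the Chern--Simons functional so that gauge transformations change it by integers, and so that an anti-self-dual (ASD) $\SU(2)$ connection $A$ on $[s,t]\times Y$ has energy
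\begin{equation}\label{eq:energy}
\cs(A|_{\{s\}\times Y})-\cs(A|_{\{t\}\times Y}).
\end{equation}
This formula holds for any metric on $[s,t]\times Y$. The function $\cs:\sR(Y)\to\R/\Z$ is constant on each of the finitely many components of $\sR(Y)$. We let $N(Y)$ be the number of its values, and $\cC\subset\R$ their preimage. Thus $\cC$ is invariant under integer translations and has $N(Y)$ points in $[0,1)$.

\begin{definition}
Let $\Sigma\subset(0,1)\times Y$ be a closed, connected, oriented, embedded surface, and let $\sX_\Sigma$ be the image of the restriction map $\sX(Y)\to\sX(\Sigma)$. We define $k(\Sigma)$ to be the least $k\geq1$ such that every complex line bundle on $\sX_\Sigma$ has $k$ continuous sections with no common zero.
\end{definition}

A surface in $Y$ will be regarded as lying in $\{\frac12\}\times Y$. The set $\sX_\Sigma$ is again semialgebraic, of dimension at most $\dim\sX(Y)$. Since a real vector bundle over a polyhedron has a nowhere vanishing section whenever its rank exceeds the dimension of the base, we have
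\begin{equation}\label{eq:k-bound}
k(\Sigma)\leq\left\lfloor\tfrac12\dim\sX_\Sigma\right\rfloor+1.
\end{equation}

Now let $X$ be a closed, oriented 4-manifold with $H_1(X;\Z)=0$ and with $b^+(X)>1$ odd. Let $w\in H^2(X;\Z)$ be a class that is odd on some embedded sphere, so that there are no projectively flat connections on $U(2)$ bundles with $c_1=w$. We write $D^w_X$ for the Donaldson invariant, as in \cite{km-structure}. A \emph{monomial} will mean a product of classes in $H_2(X;\Z)$, each of degree $2$, and copies of the point class $x$, of degree $4$. The value of $D^w_X$ on a monomial $z$ is computed from the moduli space of projectively ASD connections of energy $\kappa$, where
\begin{equation}\label{eq:index}
8\kappa=\deg z+3\big(1+b^+(X)\big).
\end{equation}

We recall from \cite[\S5.2 and \S9.2]{dk} and \cite[\S2]{km-structure} how a factor $[\Sigma]$ of $z$ is treated when $w|_\Sigma=0$. The Dirac operators coupled to $\SU(2)$ connections on $\Sigma$ have a determinant line bundle, whose dual $\cL_\Sigma$ is equivariant for the gauge group. We give it an invariant Hermitian metric. One cuts the moduli space down by the zero set of a section of $\cL_\Sigma$, pulled back from the irreducible connections on a neighborhood of $\Sigma$. For a generic metric and generic sections, $D^w_X(z)$ is a multiple of the signed count of the points that survive all of the cuts. Generic metrics are dense, and a smooth section can be made generic by a uniformly small perturbation. We will use only the following consequence.

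\begin{lemma}\label{lem:exists}
Suppose that $D^w_X([\Sigma_1]\cdots[\Sigma_p]\,z)\neq0$, where $z$ is a monomial and the $\Sigma_i$ are disjoint embedded surfaces on which $w$ vanishes. Let $s_i$ be a smooth, gauge-equivariant section of $\cL_{\Sigma_i}$ for each $i$. Then for a dense set of metrics on $X$ there is a projectively ASD connection $A$, with energy given by \eqref{eq:index} for the monomial $[\Sigma_1]\cdots[\Sigma_p]\,z$, such that $|s_i(A|_{\Sigma_i})|<1$ for all $i$. \qed
\end{lemma}

The freedom to choose the sections is useful because they need not vanish at reducible \emph{flat} connections.

\begin{lemma}\label{lem:sections}
Let $\Sigma\subset(0,1)\times Y$ be as above and let $k=k(\Sigma)$. There are smooth, gauge-equivariant sections $s_1,\dots,s_k$ of $\cL_\Sigma$ such that $\max_j|s_j(B)|\geq2$ for every flat connection $B$ representing a point of $\sX_\Sigma$.
\end{lemma}

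\begin{proof}
Let $\tilde{\mathcal B}$ be the Hilbert manifold of connections on $\Sigma$ modulo based gauge transformations. Then $\cL_\Sigma$ is an $\SU(2)$-equivariant line bundle on $\tilde{\mathcal B}$, and the flat connections in the statement form a compact invariant subset $R\subset\tilde{\mathcal B}$ with quotient $\sX_\Sigma$.

We claim that the stabilizer of each $B\in R$ acts trivially on the fiber of $\cL_\Sigma$ at $B$. The element $-1$ acts trivially, because the coupled Dirac operator has index zero. If the stabilizer is $\SU(2)$, then it has no nontrivial characters. If it is $U(1)$, then $B$ splits as $L\oplus L^{-1}$, and the weight of the action is, up to sign, the difference between the indices of the Dirac operators coupled to $L$ and $L^{-1}$. Both indices are zero because $L$ is flat. This proves the claim.

It follows that $\cL_\Sigma|_R$ descends to a line bundle on $\sX_\Sigma$, so it has $k$ continuous equivariant sections with no common zero. Using a partition of unity, we approximate these uniformly on $R$ by smooth sections defined on all of $\tilde{\mathcal B}$, and then we average over $\SU(2)$. For a close enough approximation the results still have no common zero on $R$, and we finish by rescaling them.
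\end{proof}

We fix these sections, and call $W=[0,k+2]\times Y$ a \emph{block}. For $1\leq j\leq k$, let $\Sigma_j\subset(j,j+1)\times Y$ be the translate of $\Sigma$ by $j$. We fix a metric on $Y$ and regard $s_j$ as a section of $\cL_{\Sigma_j}$.

\begin{lemma}\label{lem:small-energy}
For every $\delta>0$ there are a constant $\epsilon>0$ and a neighborhood of the product metric on $W$ with the following property. If $A$ is an $\SU(2)$ connection on $W$ that is ASD for a metric in this neighborhood and has energy less than $\epsilon$, then
\begin{enumerate}
\item $|s_j(A|_{\Sigma_j})|>1$ for some $j$, and
\item $\cs(A|_{\{1\}\times Y})$ is at distance less than $\delta$ from $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples whose energies tend to zero and whose metrics converge to the product metric. By Uhlenbeck's theorem \cite[\S4.4]{dk}, after gauge transformations a subsequence converges smoothly on compact subsets of the interior of $W$ to a flat connection $A_\infty$. The restrictions of $A_\infty$ to the surfaces $\Sigma_j$ all represent the same point of $\sX_\Sigma$, so $|s_j(A_\infty|_{\Sigma_j})|\geq2$ for some $j$. We also have $\cs(A_\infty|_{\{1\}\times Y})\in\cC$. Both conclusions are open and gauge invariant, so they hold for late terms of the subsequence, which is a contradiction.
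\end{proof}

We can now prove our replacement for the vanishing argument in \cite[Proposition~4.3]{bs-genus2}.

\begin{proposition}\label{prop:neck}
Suppose that $Y$ is embedded in $X$, with $w|_Y=0$. Let $\Sigma\subset(0,1)\times Y$ be a surface as above in a collar of $Y$, with homology class $\sigma\in H_2(X;\Z)$, and write $k=k(\Sigma)$ and $N=N(Y)$. If $z$ is a monomial and $D^w_X(\sigma^mz)\neq0$, then
\[ 2m+\deg z>\frac{8m}{kN}-3b^+(X)-19. \]
\end{proposition}

\begin{proof}
Let $\kappa=\frac18(2m+\deg z+3+3b^+(X))$ and $n=\lfloor m/k\rfloor$. We apply Lemma~\ref{lem:small-energy} twice: first with $\delta=1$ to get a constant $\epsilon_1$, and then with $\delta=\frac12\min(\epsilon_1,1)$ to get a constant $\epsilon_2$. From now on $\delta$ denotes the second of these values. Fix an integer $L>\kappa/\epsilon_2$.

We identify a collar of $Y$ with a long cylinder made of consecutive blocks. There are $n+1$ runs of $L$ blocks each, and between any two successive runs there is one more block, which we call \emph{marked}. We represent $nk$ of the factors of $\sigma^m$ by the surfaces $\Sigma_1,\dots,\Sigma_k$ in the $n$ marked blocks, and we use the sections $s_1,\dots,s_k$ in each marked block. Lemma~\ref{lem:exists} provides a metric on $X$, close enough to the product metric on every block for both applications of Lemma~\ref{lem:small-energy}, and a projectively ASD connection $A$ of energy $\kappa$ such that $|s_j(A|_{\Sigma_j})|<1$ for all $j$ in every marked block. Since $w|_Y=0$, we can view $A$ on the cylinder as an $\SU(2)$ connection on a trivialized bundle. By \eqref{eq:energy}, the real-valued function
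\[ c(t)=\cs(A|_{\{t\}\times Y}) \]
is nonincreasing.

Conclusion (1) of Lemma~\ref{lem:small-energy} fails on each marked block, so $A$ has energy at least $\epsilon_1$ there. On the other hand, each run contains a block on which the energy is at most $\kappa/L<\epsilon_2$. By conclusion (2), we can therefore choose a time $t_i$ in the $i$th run and a value $\ell_i\in\cC$, for $0\leq i\leq n$, such that
\[ |c(t_i)-\ell_i|<\delta. \]
A marked block lies between $t_{i-1}$ and $t_i$, so
\[ \ell_{i-1}-\ell_i>c(t_{i-1})-c(t_i)-2\delta\geq\epsilon_1-2\delta\geq0. \]
Thus $\ell_0>\ell_1>\dots>\ell_n$. As $\cC$ has period $1$ and $N$ points per period, this implies that $\ell_0-\ell_n\geq\lfloor n/N\rfloor$. We conclude that
\[ \kappa\geq c(t_0)-c(t_n)>\left\lfloor\frac nN\right\rfloor-1=\left\lfloor\frac m{kN}\right\rfloor-1>\frac m{kN}-2, \]
and multiplying by $8$ gives the desired inequality.
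\end{proof}

\begin{remark}
The proof uses a single smooth instanton on a closed manifold. It involves no gluing theory and no transversality on $\R\times Y$, and it ignores the constraints coming from $z$. In particular, the classes in $z$ may be represented by surfaces that cross the neck.
\end{remark}

\section{Symplectic 4-manifolds and the Thurston norm}\label{sec:symplectic}

To apply Proposition~\ref{prop:neck} we need nonzero invariants $D^w_X(\sigma^mz)$ in which $m$ is large compared to $\deg z$. These come from the following two results. A surface of genus $g$ is called \emph{tight} if its self-intersection is $2g-2>0$, and we write $\bar D(z)=D^w_X\big((1+\frac x2)z\big)$.

\begin{theorem}[{\cite[Theorems~1.7 and 8.1]{km-structure}, \cite[Theorem~1.1]{sivek}}]\label{thm:structure}
Let $X$ and $w$ be as in Section~\ref{sec:neck}, and suppose that $X$ contains a tight surface. Then there are finitely many distinct \emph{basic classes} $K_r\in H^2(X;\Z)$ and nonzero rational numbers $a_r$ such that
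\[ \bar D(e^h)=e^{h\cdot h/2}\sum_ra_re^{K_r\cdot h} \]
for all $h\in H_2(X;\R)$. If $X$ is symplectic, then its canonical class is a basic class.
\end{theorem}

\begin{proposition}\label{prop:growth}
In the setting of Proposition~\ref{prop:neck}, suppose that $X$ is symplectic and contains a tight surface, and that $\sigma\neq0$ in $H_2(X;\R)$. Then $kN\geq2$. If some basic class pairs nontrivially with $\sigma$, then $kN\geq4$.
\end{proposition}

\begin{proof}
Since $\Sigma$ is disjoint from its translates, we have $\sigma\cdot\sigma=0$. Theorem~\ref{thm:structure} thus gives
\begin{equation}\label{eq:series}
\bar D(e^{t\sigma+uh})=e^{tu(\sigma\cdot h)}\sum_{j\in\Z}e^{jt}f_j(uh),
\qquad\text{where }
f_j(h)=e^{h\cdot h/2}\sum_{K_r\cdot\sigma=j}a_re^{K_r\cdot h}.
\end{equation}
Distinct exponentials are linearly independent, so $f_j$ is not identically zero if some basic class satisfies $K_r\cdot\sigma=j$.

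Suppose first that this happens for some $j\neq0$. Let $P$ be the lowest-order nonzero homogeneous term in the Taylor series of $f_j$, say of degree $e$, and choose an integral class $h$ with $P(h)\neq0$. The coefficient of $u^e$ in \eqref{eq:series} has the form
\[ \sum_{m\geq0}\frac{t^m}{m!\,e!}\,\bar D(\sigma^mh^e)=\sum_{i\in\Z}p_i(t)e^{it}, \]
where the $p_i$ are polynomials, almost all zero, and $p_j$ is the nonzero constant $P(h)$. The right side is therefore not a polynomial in $t$, and so $\bar D(\sigma^mh^e)\neq0$ for infinitely many $m$. For each of these we apply Proposition~\ref{prop:neck} with $z=h^e$ or $z=xh^e$. Dividing by $m$ and letting $m\to\infty$ gives $2\geq8/(kN)$, or $kN\geq4$.

Now suppose that every basic class vanishes on $\sigma$. The canonical class is basic, so $f_0$ has a nonzero homogeneous term $P$, say of degree $e$. Choose an integral class $h$ for which both $P(h)$ and $\sigma\cdot h$ are nonzero. Only $j=0$ contributes to \eqref{eq:series}, and the coefficient of $t^mu^{m+e}$ tells us that
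\[ \bar D(\sigma^mh^{m+e})=(m+e)!\,(\sigma\cdot h)^mP(h)\neq0 \]
for all $m$. This time we take $z=h^{m+e}$ or $z=xh^{m+e}$ in Proposition~\ref{prop:neck}, and in the limit we get $4\geq8/(kN)$, or $kN\geq2$.
\end{proof}

We construct $X$ from a taut foliation, as in \cite{km-p} and \cite[Corollary~4.5]{bs-genus2}.

\begin{theorem}\label{thm:kN}
Let $Y$ be irreducible, and let $S\subset Y$ be a connected, Thurston norm-minimizing surface of genus $g\geq1$ with $[S]\neq0$. Then every connected surface $\Sigma\subset(0,1)\times Y$ homologous to $S$ satisfies
\[ k(\Sigma)N(Y)\geq\begin{cases}2,&g=1,\\4,&g\geq2.\end{cases} \]
\end{theorem}

\begin{proof}
Gabai \cite[Theorem~5.5]{gabai} proved that $S$ is a leaf of a co-oriented taut foliation of $Y$, which is smooth if $g\geq2$. By \cite{eliashberg-thurston}, extended in \cite{bowden,kazez-roberts} to the foliations that arise when $g=1$, there is a symplectic form on $[-1,1]\times Y$ that weakly fills contact structures on both boundary components. Using Eliashberg's caps \cite{eliashberg}, Kronheimer and Mrowka \cite[Proposition~15]{km-p} embed this cylinder in a closed symplectic 4-manifold $X$ such that
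\begin{itemize}
\item $H_1(X;\Z)=0$, and $b^+(X)>1$ is odd;
\item $X$ contains a tight surface; and
\item the restriction map $H^2(X;\Z)\to H^2(Y;\Z)$ is onto.
\end{itemize}
These properties survive a symplectic blow-up at a point away from $Y$ and from the tight surface. We perform one, and let $w$ be Poincar\'e dual to the exceptional sphere. Then $w$ is odd on that sphere and $w|_Y=0$. The surjectivity of the restriction map implies that $\sigma=[S]$ is nonzero in $H_2(X;\R)$, so Proposition~\ref{prop:growth} gives $k(\Sigma)N(Y)\geq2$.

If $g\geq2$, then the symplectic form on the cylinder is $\Omega+\epsilon\,d(t\alpha)$, where $\alpha$ is a 1-form defining the foliation and $\Omega$ is a closed 2-form on $Y$ that is positive on the leaves. The leaf $\{0\}\times S$ is thus a symplectic surface of self-intersection zero, and the adjunction formula gives $|K_X\cdot\sigma|=2g-2\neq0$. Since $K_X$ is a basic class, Proposition~\ref{prop:growth} now gives $k(\Sigma)N(Y)\geq4$.
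\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cs}]
Take a norm-minimizing surface in a nonzero homology class, chosen to have positive norm if possible. Each of its components is norm-minimizing. Since $Y$ is irreducible, some component $S$ is homologically nontrivial of genus at least $1$, and we can take its genus to be at least $2$ if the norm is positive. We apply Theorem~\ref{thm:kN} with $\Sigma=S$, noting that $k(S)\leq\lfloor d/2\rfloor+1$ by \eqref{eq:k-bound}.
\end{proof}

\section{Torsion-free homology}\label{sec:torsion-free}

Suppose that $Y$ is $\SU(2)$-abelian and that $H_1(Y;\Z)\cong\Z^b$. Then $\sX(Y)$ is the quotient of the torus $U(1)^b$ by inversion. It is connected and has dimension $b$, so in the notation of Theorem~\ref{thm:cs} we have
\begin{equation}\label{eq:abelian}
d=b\qquad\text{and}\qquad N=1.
\end{equation}
This is already enough for the first case of our main theorem.

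\begin{proof}[Proof of Theorem~\ref{thm:main} in the case $b=1$]
If $Y$ is prime and is not $S^1\times S^2$, then it is irreducible. If it were also $\SU(2)$-abelian, then \eqref{eq:abelian} would give $(\lfloor d/2\rfloor+1)N=1$, contradicting Theorem~\ref{thm:cs}.
\end{proof}

For most larger values of $b$ we can find a representation onto the quaternion group $Q_8\subset\SU(2)$, using the classical description of the obstruction to such a lift.

\begin{lemma}\label{lem:quaternion}
Let $Y$ be $\SU(2)$-abelian, with $H_1(Y;\Z)\cong\Z^b$ and $b\geq2$. Then $b=3$, and the triple cup product on $H^1(Y;\Z)$ is nonzero.
\end{lemma}

\begin{proof}
Let $V=H^1(Y;\F_2)$. Every class in $V$ has an integral lift and hence squares to zero, so the trilinear form
\[ \omega(u,v,v')=\langle u\cup v\cup v',[Y]\rangle \]
is alternating. A linearly independent pair $u,v\in V$ defines a surjection $\pi_1(Y)\to(\Z/2\Z)^2=Q_8/\{\pm1\}$. The obstruction to lifting it to $Q_8$ is $u^2+uv+v^2=uv$, and any lift has non-abelian image. Thus $uv\neq0$ for every such pair. By Poincar\'e duality, this says that for each $u\neq0$ the kernel of the alternating form $\omega(u,\cdot,\cdot)$ is spanned by $u$. That form has rank $b-1$, so $b$ is odd and $\omega\neq0$.

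It remains to rule out $b\geq5$. Choose a basis of $V$, and let $M$ be the matrix of $\omega(u,\cdot,\cdot)$, viewed as an alternating matrix of linear forms in the polynomial ring $\F_2[u_1,\dots,u_b]$. Let $p_i$ be the Pfaffian of the matrix obtained from $M$ by deleting row and column $i$. Then $p_i$ is homogeneous of degree $(b-1)/2$, and $M$ annihilates both $(u_1,\dots,u_b)$ and $(p_1,\dots,p_b)$. At each nonzero point of $\F_2^b$ the rank of $M$ is $b-1$, so some $p_i$ is nonzero there. In particular $M$ has rank $b-1$ over the field of fractions, which forces $p_iu_j=p_ju_i$ for all $i$ and $j$. We can therefore write
\[ p_i=Pu_i\qquad(1\leq i\leq b), \]
where $P$ is homogeneous of degree $(b-3)/2$ and has no zeros in $\F_2^b\setminus\{0\}$. If $b\geq5$ then $0<\deg P<b$, and this contradicts the Chevalley--Warning theorem.
\end{proof}

\begin{lemma}\label{lem:three-torus}
Let $Y$ be closed, orientable, and irreducible, with $b_1(Y)=3$. If the Thurston norm of $Y$ vanishes and the triple cup product on $H^1(Y;\Z)$ does not, then $Y\cong T^3$.
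\end{lemma}

\begin{proof}
The group $H_2(Y;\Z)$ is generated by incompressible tori, so there are three such tori $T_1,T_2,T_3$ with nonzero triple intersection number. They are nonseparating, and they have a point in common no matter how each of them is isotoped.

Each $T_i$ can be isotoped into a piece of the JSJ decomposition of $Y$, and all three must land in the same piece $Z$. This piece is not atoroidal, since then the $T_i$ would be boundary-parallel in $Z$ and could be made disjoint. Hence $Z$ is Seifert fibered, and we can isotope each $T_i$ to be vertical or horizontal \cite[\S1.2]{hatcher}. Three vertical tori lying over curves in general position have no common point, so one of the $T_i$ is horizontal. A horizontal surface meets every boundary component of $Z$, so $Z=Y$. Cutting $Y$ along this nonseparating horizontal torus gives $T^2\times[0,1]$. Thus $Y$ is a torus bundle, and its monodromy is trivial because $b_1(Y)=3$.
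\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the case $b\geq2$ remains, and here $Y$ is irreducible. Suppose that it is $\SU(2)$-abelian. Lemma~\ref{lem:quaternion} says that $b=3$ and that the triple cup product is nonzero. By \eqref{eq:abelian} we have $(\lfloor d/2\rfloor+1)N=2$, so Theorem~\ref{thm:cs} implies that the Thurston norm of $Y$ vanishes. Now $Y\cong T^3$ by Lemma~\ref{lem:three-torus}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sl2}]
Suppose that $Y$ has no irreducible $\SL_2(\C)$ representations. Then neither do its prime summands, whose fundamental groups are quotients of $\pi_1(Y)$. By \cite{zentner}, none of these summands is a homology sphere other than $S^3$. A non-abelian $\SU(2)$ representation is irreducible, so by Theorem~\ref{thm:main} every nontrivial summand is $S^1\times S^2$ or $T^3$. There is at most one such summand, because otherwise $\pi_1(Y)$ would surject onto a free group of rank 2.
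\end{proof}

\section{Representation varieties and connected sums of $S^1\times S^2$}\label{sec:recognition}

To prove Theorem~\ref{thm:recognition}, we need a bound on $k(\Sigma)$ that does not involve the dimension of the character variety.

\begin{lemma}\label{lem:k-one}
If $H^2(\sR(Y);\Z)=0$, then every class in $H_2(Y;\Z)$ is represented by a connected surface $\Sigma\subset(0,1)\times Y$ with $k(\Sigma)=1$.
\end{lemma}

\begin{proof}
Start with any connected representative, and attach thin tubes to it along disjoint arcs in $(0,1)\times Y$ that represent generators of $\pi_1(Y)$. The resulting surface $\Sigma$ lies in the same homology class, and $\pi_1(\Sigma)\to\pi_1(Y)$ is onto. Then $\sX(Y)\to\sX_\Sigma$ is a homeomorphism, so it suffices to show that every complex line bundle on $\sX(Y)$ is trivial.

The pullback of such a bundle to $\sR(Y)$ is $\SU(2)$-equivariant, and it has a unit section $s$ because $H^2(\sR(Y);\Z)=0$. Since $\SU(2)$ is simply connected, there is a unique continuous function $\phi:\SU(2)\times\sR(Y)\to\R$ such that $\phi(1,\rho)=0$ and
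\[ s(g\rho)=e^{i\phi(g,\rho)}\,g\cdot s(\rho). \]
Uniqueness implies that $\phi(g'g,\rho)=\phi(g',g\rho)+\phi(g,\rho)$. Integrating over $g'$ against Haar measure, we see that $f(\rho)=\int\phi(g',\rho)\,dg'$ satisfies $f(\rho)=f(g\rho)+\phi(g,\rho)$. The section $e^{if}s$ is therefore equivariant, and it descends to a trivialization over $\sX(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
The variety $\sR(Y)$ is the product of the varieties $\sR(Y_i)$ of the prime summands of $Y$. Since $\sR(S^1\times S^2)=\SU(2)$, and since $\sR(Z)$ is a point when $Z$ is an $\SU(2)$-abelian homology sphere, one implication is immediate.

Conversely, suppose that $\sR(Y)\cong\SU(2)^n$. Each $\sR(Y_i)$ is a retract of $\SU(2)^n$, so it is connected and has $H^2(\sR(Y_i);\Z)=0$. In particular $N(Y_i)=1$. If $Y_i$ were irreducible with $b_1(Y_i)>0$, then Lemma~\ref{lem:k-one} and Theorem~\ref{thm:kN} would give $1\geq2$. Thus each $Y_i$ is either $S^1\times S^2$ or a rational homology sphere. In the latter case the trivial representation is an isolated point of $\sR(Y_i)$, because its Zariski tangent space is $\Hom(\pi_1(Y_i),\R^3)=0$. Then $\sR(Y_i)$ is a single point, so the sum of all such $Y_i$ is an $\SU(2)$-abelian homology sphere. Comparing dimensions shows that there are exactly $n$ copies of $S^1\times S^2$.
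\end{proof}

\section{Homology with torsion}\label{sec:torsion}

When $H_1(Y;\Z)$ has torsion the abelian representations no longer form a connected set, but Theorem~\ref{thm:kN} still applies if they have few enough components.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
Suppose that $Y$ is $\SU(2)$-abelian. As in the proof of Theorem~\ref{thm:cs}, there is a connected, norm-minimizing surface $S\subset Y$ of genus at least $2$ with $[S]\neq0$. Every loop in $S$ has intersection number zero with $S$, so the image of $H_1(S;\Z)$ in $H_1(Y;\Z)$ has rank at most $b_1(Y)-1\leq1$. Every representation of $\pi_1(Y)$ is conjugate into $U(1)$, so $\dim\sX_S\leq1$ and hence $k(S)=1$ by \eqref{eq:k-bound}. Theorem~\ref{thm:kN} now says that $N(Y)\geq4$.

Let $T$ be the torsion subgroup of $H_1(Y;\Z)$. The components of $\sX(Y)$ correspond to the characters $T\to U(1)$, taken up to inversion. If $T$ is cyclic of order at most $5$, then there are at most three of these, which is a contradiction. Otherwise $T\cong(\Z/2\Z)^2$, and each component contains a representation with image in $\{\pm1\}$. The Chern--Simons invariant of such a representation depends only on its class in the oriented bordism group $\Omega_3(B(\Z/2\Z))\cong\Z/2\Z$. Thus $N(Y)\leq2$, and again we have a contradiction.
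\end{proof}

Finally, we construct the surface bundles from the introduction. They are unions of two Seifert fibered spaces, in the manner of Motegi's $\SU(2)$-abelian rational homology spheres \cite{motegi}. We use three pieces. For each one we specify the class $h$ of a regular fiber and a basis $m,\ell$ of the peripheral subgroup.
\begin{itemize}
\setlength{\itemsep}{0.4em}
\item The manifold $M_4$ fibers over $D^2(2,4)$, with Seifert invariants $(\frac12,-\frac14)$ and group $\langle a,b\mid a^2=b^4\rangle$. We set $h=a^2$, $m=ab^{-1}$, and $\ell=hm^{-4}$.
\item The manifold $M_3$ fibers over $D^2(3,3)$, with Seifert invariants $(\frac13,\frac13)$ and group $\langle u,v\mid u^3=v^3\rangle$. We set $h=u^3$, $m=h(uv)^{-1}$, and $\ell=hm^{-3}$.
\item The manifold $M_0$ is $F\times S^1$, where $F$ is a torus with one boundary component. We let $h=m$ be the circle factor, and $\ell=\partial F$.
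\end{itemize}
In each case $\ell$ is nullhomologous, and the presentations give
\[ H_1(M_4)\cong\Z m\oplus\Z/2\Z,\qquad H_1(M_3)\cong\Z m\oplus\Z/3\Z,\qquad H_1(M_0)\cong\Z m\oplus\Z^2. \]
For $n=3,4$, the map $H_1(M_n)\to\Z$ sending $m$ to $1$ sends $h$ to $n$. It is therefore induced by a fibration over $S^1$ whose fiber is an $n$-fold cover of the base orbifold. This fiber has boundary $\ell$ and Euler characteristic $-1$, so all three pieces are $F$-bundles over $S^1$.

\begin{lemma}\label{lem:pieces}
A representation $\rho:\pi_1(M_n)\to\SU(2)$, where $n\in\{0,3,4\}$, has abelian image if and only if $\rho(\ell)=1$. If its image is non-abelian then $\rho(h)=\pm1$, and if moreover $n=4$ then $\rho(m)\neq\pm1$.
\end{lemma}

\begin{proof}
An abelian representation kills $\ell$ because $\ell$ is nullhomologous. Suppose that $\rho$ is non-abelian. Then $\rho(h)=\pm1$, since $h$ is central. If $n=0$, then the images of the two generators of $\pi_1(F)$ cannot commute, so $\rho(\ell)\neq1$. In the other two cases we identify $\SU(2)$ with the unit quaternions and omit $\rho$ from the notation.

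If $n=4$ then $a\neq\pm1$, so $a^2=b^4=-1$. Thus $a$ is purely imaginary, and the imaginary part of $b$ has norm $1/\sqrt2$. These imaginary parts are not parallel, so
\[ |\operatorname{Re}m|=|\langle\operatorname{Im}a,\operatorname{Im}b\rangle|<\tfrac1{\sqrt2}. \]
It follows that $m\neq\pm1$ and that $m^4\neq-1$, and hence that $\ell=-m^{-4}\neq1$.

If $n=3$ then $\ell=h^{-2}(uv)^3=(uv)^3$. Changing the signs of both $u$ and $v$ does not affect $uv$, so we may assume that $u^3=v^3=1$. Then $u$ and $v$ have real part $-\frac12$, and their imaginary parts are non-parallel vectors of norm $\sqrt3/2$. This gives
\[ \operatorname{Re}(uv)=\tfrac14-\langle\operatorname{Im}u,\operatorname{Im}v\rangle\in\left(-\tfrac12,1\right), \]
and so $\ell=(uv)^3\neq1$.
\end{proof}

\begin{proposition}\label{prop:examples}
For $n\in\{0,3\}$, let $Y_n$ be obtained by gluing $M_4$ to $M_n$ so that $m$ is identified with $m$ and $\ell$ with $\ell$. Then $Y_n$ is an $\SU(2)$-abelian genus-2 surface bundle over $S^1$, and
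\[ H_1(Y_0;\Z)\cong\Z^3\oplus\Z/2\Z,\qquad H_1(Y_3;\Z)\cong\Z\oplus\Z/6\Z. \]
\end{proposition}

\begin{proof}
The two fibrations over $S^1$ fit together along the boundary, and the homology follows from the Mayer--Vietoris sequence. Let $\rho:\pi_1(Y_n)\to\SU(2)$ be a representation.

Suppose that $\rho(\ell)\neq1$. By Lemma~\ref{lem:pieces}, the restrictions of $\rho$ to both pieces are non-abelian, so $\rho$ sends both Seifert fibers to $\pm1$, and $\rho(m)\neq\pm1$. If $n=0$ this is impossible, because $m$ is the fiber of $M_0$. If $n=3$ it is also impossible, because the two fibers are $\ell m^4$ and $\ell m^3$.

Thus $\rho(\ell)=1$, and both restrictions are abelian. If $\rho(m)\neq\pm1$, then both images lie in the unique maximal torus containing $\rho(m)$. If $\rho(m)=\pm1$, then $\rho(\pi_1(M_4))\subset\{\pm1\}$, because $H_1(M_4)$ is generated by $m$ and an element of order 2. In either case $\rho$ has abelian image.
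\end{proof}

\begin{remark}
The character variety of $Y_3$ has dimension $1$ and four components, while that of $Y_0$ has dimension $3$ and two components. Both manifolds are irreducible and have nonzero Thurston norm, so both attain the bound of $4$ in Theorem~\ref{thm:cs}.
\end{remark}

\end{document}
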